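\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{indentfirst}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{statement}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{center}
\textbf{\large The exact growth rate in the quantitative Borsuk problem\\ for parts of at most half the diameter}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\chi(n,d)$ be the least number of parts of diameter at most $d$ that suffices to partition every subset of $\R^n$ of unit diameter. The ball shows that $\chi(n,d)\ge d^{-n}$, while the best known upper bound has base $\sqrt{d^{-2}+1/2}$. We close this exponential gap for all $d\le 1/2$ by proving that $\chi(n,d)=(1/d+o(1))^n$. In particular, $(2+o(1))^n$ parts are necessary and sufficient to halve the diameter. For sets of unit mean width we find the exact base for every $d$: it equals $1/d$ for $d\le 1/2$ and $1+1/(4d^2)$ for $d\ge 1/2$.
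\end{abstract}

\section{Introduction}

K.~Borsuk~\cite{borsuk} asked in 1933 whether $n+1$ parts always suffice to decrease the diameter of a bounded set in $\R^n$. Denote by $b(n)$ the number of parts that is really needed. J.~Kahn and G.~Kalai~\cite{KK} proved that $b(n)>n+1$ for large $n$, and a counterexample in dimension 9 was recently announced~\cite{OpenAI}. In the first open dimension, A.~Tolmachev and V.~Voronov~\cite{TV} split every set of unit diameter in $\R^4$ into 8 parts of diameter below $0.9999$. The number of parts has since been lowered to 7~\cite{ABPR7} and to 6 (see~\cite{Tolmachev}).

Behind such statements lies the \emph{quantitative Borsuk problem} (see~\cite{Voronov,BR}): how small can the parts be made when their number is given?

\begin{definition}
Let $\chi(n,d)$ be the least $k$ such that every set in $\R^n$ of diameter at most 1 has a partition into $k$ parts of diameter at most $d$. Let $\beta_{n,k}=\inf\{d:\chi(n,d)\le k\}$.
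\end{definition}

A set of diameter $d$ has no more volume than a ball of diameter $d$. Hence the ball of unit diameter gives
\begin{equation}\label{eq:lower}
\chi(n,d)\ge d^{-n},\qquad \beta_{n,k}\ge k^{-1/n}.
\end{equation}
It is natural to ask whether some other set is substantially harder to partition. D.~Gale~\cite{Gale} conjectured that the ball is the worst set for $k=n+1$, but this fails already in $\R^3$~\cite{Voronov}.

In the other direction, O.~Schramm~\cite{Schramm} and J.~Bourgain and J.~Lindenstrauss~\cite{BL} proved that $b(n)\le(\sqrt{3/2}+o(1))^n$. The corresponding estimate for smaller parts is as follows.

\begin{theorem}[A.~Bikeev, A.~Raigorodskii~\cite{BR}]\label{thm:BR}
For fixed $0<d<1$,
\[
\chi(n,d)\le\Bigl(\sqrt{d^{-2}+1/2}+o(1)\Bigr)^n .
\]
\end{theorem}

According to~\cite{BVR}, this is the strongest known upper bound for every $d<1$. It exceeds~\eqref{eq:lower} by an exponential factor, and to our knowledge the growth rate of $\chi(n,d)$ has not been determined for any $d<1$. We determine it for all $d\le1/2$. Put
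\[
\Phi(d)=\begin{cases}
\dfrac1d, & 0<d\le \dfrac12,\\[2ex]
1+\dfrac1{4d^2}, & d\ge \dfrac12 .
\end{cases}
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for $n\ge6$ and $0<d\le1$,
\[
\chi(n,d)\le\Phi(d)^n\exp\Bigl(\frac Cd\sqrt{n\log n}\Bigr).
\]
Consequently,
\[
\lim_{n\to\infty}\chi(n,d)^{1/n}=\frac1d\qquad\text{for every } 0<d\le\frac12 .
\]
\end{theorem}

This solves the quantitative Borsuk problem asymptotically whenever there are at least $2^n$ parts, and shows that in this range the ball is asymptotically the worst set.

\begin{corollary}\label{cor:beta}
As $n\to\infty$, we have $\beta_{n,k}=(1+o(1))\,k^{-1/n}$ uniformly in $k\ge 2^n$.
\end{corollary}

The main step of the proof uses only the mean width, which never exceeds the diameter. For this larger class of sets the function $\Phi$ is the exact answer for all $d$.

\begin{theorem}\label{thm:width}
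Let $\chi_w(n,d)$ be the least $k$ such that every set in $\R^n$ of mean width at most 1 has a partition into $k$ parts of diameter at most $d$. Then
\[
\lim_{n\to\infty}\chi_w(n,d)^{1/n}=\Phi(d)\qquad\text{for every } d>0 .
\]
\end{theorem}

Theorem~\ref{thm:width} is a sharp form of Sudakov's inequality for partitions by diameter. It also explains the threshold $1/2$: among sets of a given mean width, the ball is asymptotically the worst one precisely when $d\le1/2$.

Two standard approaches cannot give Theorem~\ref{thm:main}. A universal cover has volume at least $(1-o(1))^n$ times that of the Jung ball~\cite{ABPRcover}, so it needs at least $(\sqrt2/d-o(1))^n$ parts. Covering by balls of diameter $d$, which is the method behind Theorem~\ref{thm:BR}, also loses an exponential factor (Appendix~\ref{app:balls}).

Instead, we observe a random point of the set through Gaussian noise. If the set has no large part of small diameter, then the point has a distant partner which produces the same observation. This partner is correlated with the noise, and the correlation forces the mean width to be large.

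The tools come from several sources. We use R.~Eldan's stochastic localization~\cite{Eldan13} and M.~Costa's concavity of entropy power~\cite{Costa}. Gaussian width has been compared with information and estimation error in~\cite{Eldan18,BWO,Liu,PZ,Zadik}, and rate--distortion theory was applied to coverings by balls in~\cite{ABPRsym}. The new ingredient is the use of the distant partner in Proposition~\ref{st:key}. The lower bound in Theorem~\ref{thm:width} combines random sets, as in~\cite{ABP}, with the container argument of D.~Kleitman and K.~Winston~\cite{KW}.

\section{Mean width and Gaussian noise}

Throughout the paper, logarithms are natural, $\mathbb B$ is the ball of radius 1 centered at the origin, and $G$ is a standard Gaussian vector in $\R^n$ with density $\varphi$. The letters $C,C_0,C_1,\dots$ denote absolute constants.

\begin{definition}
The \emph{support function} of a bounded set $A\subset\R^n$ is $h_A(\theta)=\sup_{x\in A}\langle x,\theta\rangle$. The \emph{mean width} $w(A)$ is the average of $h_A(\theta)+h_A(-\theta)$ over the unit sphere.
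\end{definition}

The mean width is monotone under inclusion, and
\begin{equation}\label{eq:width}
w(A)\le\diam A,\qquad \E h_A(G)=\tfrac12\, w(A)\,\E|G|\le\tfrac12\sqrt n\,w(A).
\end{equation}
We will use the following classical facts.

\begin{enumerate}
\item[(F1)] \emph{Gaussian concentration}~\cite{LT}. If $f$ is $L$-Lipschitz and $t>0$, then $\Prob\bigl(f(G)>\E f(G)+t\bigr)\le e^{-t^2/(2L^2)}$.
\item[(F2)] \emph{Sudakov's inequality}~\cite{LT}. For every $K>0$, a set with $w(A)\le1$ can be covered by at most $\exp(C_0n/K^2)$ balls of diameter $K$.
\item[(F3)] \emph{A special case of Riesz's rearrangement inequality}~\cite{LL}. Among Borel sets of a given volume, the ball maximizes the probability that two independent uniform points are within a given distance of each other.
\item[(F4)] \emph{The Rogers--Zong bound}~\cite{RZ}, combined with the isodiametric inequality. For $n\ge3$ we have $\chi(n,d)\le(1+1/d)^n(n\log n+n\log\log n+5n)$.
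\end{enumerate}

Let $X$ be a random vector with finitely many values, independent of $G$. Let $Y=uX+G$ with $u>0$, and let $q$ be the density of $Y$. The \emph{mutual information} of $X$ and $Y$ is
\[
I(X;Y)=\E\log\frac{\varphi(G)}{q(Y)} .
\]
It can be computed from a continuous-time version of the observation.

\begin{statement}[see~\cite{Eldan13,EM,GSV}]\label{st:channel}
Let $X$ take finitely many values, and let $(B_t)$ be a standard Brownian motion in $\R^n$ independent of $X$. Put
\[
Y_t=tX+B_t,\qquad a_t=\E[X\mid Y_t],\qquad \Gamma_t=\operatorname{Cov}(X\mid Y_t),\qquad m(t)=\frac1n\E|X-a_t|^2 .
\]
Then:
\begin{enumerate}
\item[(a)] $W_t=Y_t-\int_0^ta_r\dd r$ is a standard Brownian motion;
\item[(b)] $I(X;Y_s)=\frac n2\int_0^s m(t)\dd t$;
\item[(c)] $m$ is continuously differentiable, and $m'(t)=-\frac1n\E\tr(\Gamma_t^2)$.
\end{enumerate}
\end{statement}

Since $\tr(\Gamma_t^2)\ge(\tr\Gamma_t)^2/n$ and $\E\tr\Gamma_t=nm(t)$, part (c) gives $m'\le-m^2$. Therefore the function
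\begin{equation}\label{eq:N}
N(t)=\exp\int_0^tm(r)\dd r=e^{2I(X;Y_t)/n}
\end{equation}
satisfies $N'=mN$ and $N''=(m'+m^2)N\le0$. This concavity is a form of Costa's theorem~\cite{Costa}.

Finally, $\Phi(d)$ is decreasing and $d\,\Phi(d)$ is nondecreasing. Thus
\begin{equation}\label{eq:Phi}
\Phi(d)\le\Phi(d')\le\frac d{d'}\,\Phi(d)\qquad\text{for }0<d'\le d .
\end{equation}

\section{Two points with the same observation}

In this section we show that if a noisy observation cannot distinguish two distant points of a set of bounded mean width, then it carries a limited amount of information.

\begin{statement}\label{st:key}
Let $V\subset\R^n$ be a finite set with $\E h_V(G)\le n$. Let $X,X'$ be random points of $V$, let $G$ be independent of $X$, and let $Y=uX+G$ with $u>0$. Suppose that $(X',Y)$ has the same distribution as $(X,Y)$, and that
\[
D=\frac1{4n}\E|X-X'|^2>0 .
\]
Then $I(X;Y)\le n\log\Phi(\sqrt D)$.
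\end{statement}

\begin{proof}
\emph{Step 1: the process.} Put $s=u^2$. Take a Brownian bridge $(Z_t)_{0\le t\le s}$ in $\R^n$, independent of $(X,X',G)$, and define
\[
Y_t=\frac tu\,Y+Z_t,\qquad B_t=Y_t-tX=\frac tu\,G+Z_t .
\]
Then $(B_t)_{t\le s}$ is a standard Brownian motion independent of $X$, so Proposition~\ref{st:channel} applies. Also $Y_s=uY$, and hence $I(X;Y_s)=I(X;Y)$.

The path $(Y_t)_{t\le s}$ is a function of $Y$ and of the independent bridge. It follows that
\begin{equation}\label{eq:same}
\bigl(X',(Y_t)_{t\le s}\bigr)\ \text{ and }\ \bigl(X,(Y_t)_{t\le s}\bigr)\ \text{ have the same distribution.}
\end{equation}
In particular, both $X-a_s$ and $X'-a_s$ have mean square $nm(s)$. By the triangle inequality,
\begin{equation}\label{eq:ms}
m(s)\ge D .
\end{equation}

\emph{Step 2: a Gaussian vector correlated with $X'$.} Fix $r\in[0,s]$ and put
\[
\Xi=\int_0^rm(t)\dd W_t+2D\,(B_s-B_r),\qquad
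\sigma^2=\int_0^rm(t)^2\dd t+4D^2(s-r).
\]
The first term of $\Xi$ is a centered Gaussian vector, because $m$ is deterministic and $W$ is a Brownian motion. This term is determined by $X$ and $(B_t)_{t\le r}$, so it is independent of the second term. Hence $\Xi$ has the distribution of $\sigma G$.

The first term is also a function of the path $(Y_t)$ alone. Using~\eqref{eq:same}, the relation $\mathrm dW_t=\mathrm dB_t+(X-a_t)\dd t$, and the independence of $X$ and $B$, we get
\[
\E\Bigl\langle X',\int_0^rm\dd W\Bigr\rangle
=\E\Bigl\langle X,\int_0^rm\dd W\Bigr\rangle
=\int_0^rm(t)\,\E\langle X,X-a_t\rangle\dd t
=n\int_0^rm(t)^2\dd t .
\]
For the second term, \eqref{eq:same} gives $\E\langle X',Y_s-Y_r\rangle=\E\langle X,Y_s-Y_r\rangle=(s-r)\E|X|^2$. Since $B_s-B_r=Y_s-Y_r-(s-r)X$ and $\E|X'|^2=\E|X|^2$,
\[
\E\langle X',B_s-B_r\rangle=(s-r)\bigl(\E|X|^2-\E\langle X,X'\rangle\bigr)=\frac{s-r}2\,\E|X-X'|^2=2nD(s-r).
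\]
Together these identities give $\E\langle X',\Xi\rangle=n\sigma^2$. On the other hand, $X'\in V$, so
\[
\E\langle X',\Xi\rangle\le\E h_V(\Xi)=\sigma\,\E h_V(G)\le\sigma n .
\]
Thus $\sigma\le1$, that is,
\begin{equation}\label{eq:budget}
\int_0^rm(t)^2\dd t+4D^2(s-r)\le1\qquad\text{for all } r\in[0,s].
\end{equation}

\emph{Step 3: the choice of $r$.} Let $N(t)$ be as in~\eqref{eq:N}, and write $\Lambda=N(s)$. We must prove that $\sqrt\Lambda\le\Phi(\sqrt D)$.

Given $\ell\in[1,\Lambda]$, choose $r$ with $N(r)=\ell$ and put $P=N'(r)$. The concavity of $N$ and~\eqref{eq:ms} give $P\ge N'(s)\ge D\Lambda$. Concavity also gives
\[
\int_0^rm^2\dd t=\int_0^r\frac{(N')^2}{N^2}\dd t\ge P\int_0^r\frac{N'}{N^2}\dd t=P\Bigl(1-\frac1\ell\Bigr),
\qquad s-r\ge\frac{\Lambda-\ell}P .
\]
Substituting into~\eqref{eq:budget}, we obtain
\begin{equation}\label{eq:P}
P\Bigl(1-\frac1\ell\Bigr)+\frac{4D^2(\Lambda-\ell)}P\le1 .
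\end{equation}

First take $\ell=\sqrt\Lambda$. By the inequality of arithmetic and geometric means, the left side of~\eqref{eq:P} is at least $4D(\sqrt\Lambda-1)$. Hence $\sqrt\Lambda\le1+1/(4D)$, which is the claim for $D\ge1/4$.

Now let $D<1/4$. The claim is $\Lambda\le1/D$, so we may assume that $\Lambda\ge4$. Take $\ell=\Lambda/2$. The left side of~\eqref{eq:P} becomes
\[
f(P)=P\Bigl(1-\frac2\Lambda\Bigr)+\frac{2D^2\Lambda}{P}.
\]
On $[D\Lambda,\infty)$ we have $f'\ge1-4/\Lambda\ge0$. Therefore $1\ge f(P)\ge f(D\Lambda)=D\Lambda$.
\end{proof}

\section{Construction of the partition}

We first find one large part, and then remove such parts one after another. The existence of a large part is an isodiametric inequality for arbitrary measures.

\begin{statement}\label{st:part}
Let $n\ge6$ and $0<d\le K$. Let $\mu$ be a probability measure on a finite set $V\subset\R^n$ with $w(V)\le1$ and $\diam V\le K$. Then there is $S\subset V$ such that
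\[
\diam S\le d,\qquad \mu(S)\ge\Phi(d)^{-n}\exp\Bigl(-C_1\frac Kd\sqrt{n\log n}\Bigr).
\]
\end{statement}

The proof occupies the next two subsections. Dilate $V$ by the factor $2\sqrt n$. Then $\diam V\le2K\sqrt n$, and $\E h_V(G)\le n$ by~\eqref{eq:width}. Call a subset of $V$ \emph{small} if its diameter is at most $2d\sqrt n$. Put $\kappa=K/d\ge1$ and
\begin{gather*}
M=\lceil20\kappa^2n\rceil,\qquad H=n\log\Phi(d)+\log(M+1)+5,\\
t=4\kappa\sqrt{2n\log n},\qquad \alpha=\frac{e^{-H-1-t}}{n^2(M+1)} .
\end{gather*}
For a suitable $C_1$ we have $\alpha\ge\Phi(d)^{-n}\exp(-C_1\kappa\sqrt{n\log n})$. It is therefore enough to derive a contradiction from the assumption
\begin{equation}\label{eq:assume}
\mu(S)\le\alpha\quad\text{for every small set } S .
\end{equation}

\subsection{Choosing the noise level}

For $0\le u\le2/d$, let $p_u(y)=\sum_{x\in V}\mu(x)\varphi(y-ux)$. For $x\in V$ and $g\in\R^n$, define
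\[
i_u(x,g)=\log\frac{\varphi(g)}{p_u(ux+g)}
=-\log\sum_{x'\in V}\mu(x')\exp\Bigl(-u\langle g,x-x'\rangle-\frac{u^2}2|x-x'|^2\Bigr),
\]
and put $J_x(u)=\E\, i_u(x,G)$. Differentiating the last expression gives
\begin{equation}\label{eq:lip}
|\nabla_g i_u|\le2K\sqrt n\,u\le4\kappa\sqrt n,\qquad
|J_x'(u)|\le2Kn+4K^2nu\le\frac{10K^2n}d .
\end{equation}

\begin{lemma}\label{lem:level}
There are $u\in(0,2/d]$ and $V_0\subset V$ with $\mu(V_0)\ge1/(M+1)$ such that one of the following holds:
\begin{enumerate}
\item[(i)] $|J_x(u)-H|\le1$ for all $x\in V_0$;
\item[(ii)] $u=2/d$, and $J_x(u)<H$ for all $x\in V_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $[0,2/d]$ into $M$ equal intervals. By~\eqref{eq:lip}, each function $J_x$ varies by at most 1 on each of them. Note that $J_x(0)=0<H$.

If $J_x$ takes the value $H$, assign $x$ to the first interval on which this happens. Then (i) holds for $x$ at the right endpoint of that interval. The remaining points satisfy (ii). We have split $V$ into $M+1$ classes, and we take $V_0$ to be a class of largest measure.
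\end{proof}

Fix such $u$ and $V_0$, and let $\nu$ be the measure $\mu$ conditioned on $V_0$. Let $X$ have distribution $\nu$ and be independent of $G$. Put $Y=uX+G$, and let $q$ be the density of $Y$. Then $\nu\le(M+1)\mu$ and $q\le(M+1)p_u$. In case (i) it follows that
\begin{equation}\label{eq:info}
I(X;Y)=\E J_X(u)-\E\log\frac{q(Y)}{p_u(Y)}\ge H-1-\log(M+1)=n\log\Phi(d)+4 .
\end{equation}

\subsection{Matching distant points}

\begin{lemma}\label{lem:match}
Assume~\eqref{eq:assume}. Then there is a random point $X'\in V_0$ such that $(X',Y)$ has the same distribution as $(X,Y)$, and
\[
\Prob\bigl(|X-X'|>2d\sqrt n\bigr)\ge1-\frac3n .
\]
\end{lemma}

\begin{proof}
The conditional distribution of $X$ given $Y=y$ is
\[
\pi_y(x)=\nu(x)\,\frac{\varphi(y-ux)}{q(y)} .
\]
Let $U_y$ be the set of all $x\in V_0$ with $\varphi(y-ux)/q(y)>ne^{H+1+t}$.

In both cases of Lemma~\ref{lem:level} we have $J_x(u)\le H+1$ on $V_0$. Hence (F1) and~\eqref{eq:lip} give $\Prob\bigl(i_u(X,G)>H+1+t\bigr)\le1/n$. Since $\E[p_u(Y)/q(Y)]=1$, Markov's inequality gives $\Prob\bigl(p_u(Y)>nq(Y)\bigr)\le1/n$. If neither of these events occurs, then $X\notin U_Y$. Thus
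\begin{equation}\label{eq:U}
\E\,\pi_Y(U_Y)\le\frac2n .
\end{equation}
By~\eqref{eq:assume}, every small set $S\subset V_0$ satisfies
\begin{equation}\label{eq:post}
\pi_y(S)\le\pi_y(U_y)+ne^{H+1+t}(M+1)\mu(S)\le\pi_y(U_y)+\frac1n .
\end{equation}

For each $y$ we now construct a symmetric probability measure $\gamma_y$ on $V_0\times V_0$ with both marginals equal to $\pi_y$. Start with the weights $\pi_y(x)$, and go through the pairs $\{x,x'\}\subset V_0$ with $|x-x'|>2d\sqrt n$ in a fixed order. For each pair, let $c$ be the smaller of its two current weights. Place mass $c$ at each of $(x,x')$ and $(x',x)$, and subtract $c$ from both weights. At the end, place the remaining weight of each point $x$ at $(x,x)$. The measure $\gamma_y$ depends continuously on $y$.

Every distant pair contains a point whose remaining weight is zero. Hence the remaining weight is supported on a small set, and by~\eqref{eq:post} the diagonal has $\gamma_y$-mass at most $\pi_y(U_y)+1/n$. Choose $X'$ so that, given $Y=y$, the pair $(X,X')$ has distribution $\gamma_y$. Averaging over $y$ and using~\eqref{eq:U} proves the lemma.
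\end{proof}

\begin{proof}[Proof of Proposition~\ref{st:part}]
Assume~\eqref{eq:assume} and take $X'$ from Lemma~\ref{lem:match}. Since $n\ge6$,
\[
D=\frac1{4n}\E|X-X'|^2\ge d^2\Bigl(1-\frac3n\Bigr)\ge\frac{d^2}2 .
\]

Consider case (ii). Both $Y-uX$ and $Y-uX'$ are standard Gaussian vectors, so $u^2\E|X-X'|^2\le4n$. This gives $D\le u^{-2}=d^2/4$, a contradiction.

In case (i), Proposition~\ref{st:key} and~\eqref{eq:Phi} give
\[
I(X;Y)\le n\log\Phi(\sqrt D)\le n\log\Phi(d)-\frac n2\log\Bigl(1-\frac3n\Bigr)\le n\log\Phi(d)+3 ,
\]
which contradicts~\eqref{eq:info}.
\end{proof}

\subsection{Removing the parts one by one}

\begin{statement}\label{st:partition}
Let $n\ge6$ and $0<d\le K$. Every set $A\subset\R^n$ with $w(A)\le1$ and $\diam A\le K$ has a partition into at most
\[
\Phi(d)^n\exp\Bigl(C_2\frac Kd\sqrt{n\log n}\Bigr)
\]
parts of diameter at most $d$.
\end{statement}

\begin{proof}
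Let $V$ be a maximal subset of $A$ with pairwise distances greater than $d/n$. A comparison of volumes gives $|V|\le(1+2Kn/d)^n$. Put $d'=d(1-2/n)$, and let $\alpha'$ be the lower bound of Proposition~\ref{st:part} with $d'$ in place of $d$.

Apply that proposition to the uniform measure on $V$, remove the resulting subset, and repeat with the remaining points. Each step removes a set of diameter at most $d'$ containing at least the fraction $\alpha'$ of the remaining points. Hence no points remain after $1+\lfloor(\log|V|)/\alpha'\rfloor$ steps.

Attach every point of $A$ to a point of $V$ at distance at most $d/n$. This gives a partition of $A$ into parts of diameter at most $d'+2d/n=d$. Finally, $d'\ge2d/3$, and $\Phi(d')^n\le e^4\Phi(d)^n$ by~\eqref{eq:Phi}. The stated bound follows.
\end{proof}

\section{Sets that need more parts than the ball}

We now prove the lower bound in Theorem~\ref{thm:width} for $d>1/2$. It is convenient to double all lengths.

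\begin{statement}\label{st:random}
Fix $d>1/2$ and $t>1$. For large $n$ there is a finite set $V\subset\R^n$ with $w(V)\le2t$ such that every partition of $V$ into parts of diameter at most $2d$ has at least $(\Phi(d)-o(1))^n$ parts.
\end{statement}

\begin{proof}
Put $\tau=1/(4d^2)\in(0,1)$, and define positive numbers $R,\rho,\delta$ by
\[
R^2=\frac{1+\tau}{2\tau},\qquad \rho^2=\frac1{2\tau(1+\tau)},\qquad \delta^2=\frac{1-\tau}{2\tau}.
\]
They satisfy
\[
R^2-\delta^2=1,\qquad \frac R\rho=1+\tau=\Phi(d),\qquad \frac\delta\rho=\sqrt{1-\tau^2},\qquad 2\rho^2(1+\tau)=4d^2 .
\]
Let $\lambda$ be the uniform probability measure on $R\mathbb B$. Let $V$ consist of $m=\lceil(R/\delta)^n\rceil$ independent points $X_1,\dots,X_m$ with distribution $\lambda$.

\emph{Step 1: the mean width.} Fix $t'$ with $1<t'<\min(t,R)$. For a unit vector $\theta$, the set $\{x\in R\mathbb B:\langle x,\theta\rangle>t'\}$ lies in a ball of radius $\sqrt{R^2-t'^2}<\delta$. Hence
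\[
\Prob\bigl(h_V(\theta)>t'\bigr)\le m\Bigl(\frac{R^2-t'^2}{R^2}\Bigr)^{n/2}\to0 .
\]
Since $h_V(\theta)\le R$, the expected average of $\max(h_V-t',0)$ over the sphere tends to zero. By Markov's inequality, $w(V)\le2t$ with probability $1-o(1)$.

\emph{Step 2: distant pairs in sets of large volume.} Let $p$ be the probability that two independent uniform points of $\rho\mathbb B$ are more than $2d$ apart. With probability at least $(1-1/e)^2$, both points have norm at least $(1-1/n)\rho$. In that case they are more than $2d$ apart as soon as the cosine of the angle between them is at most $-\tau_n$, for a suitable $\tau_n=\tau+O(1/n)$. The angle is independent of the norms, so the usual estimate for the measure of a spherical cap gives
\[
p\ge(1-\tau^2)^{n/2}e^{-o(n)}=(\delta/\rho)^ne^{-o(n)} .
\]
Put $\lambda_0=(\rho/R)^n$. By (F3), if $Q\subset R\mathbb B$ is a Borel set with $\lambda(Q)\ge\lambda_0$, then two independent uniform points of $Q$ are more than $2d$ apart with probability at least $p$.

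For a point $x$ and a Borel set $Q\subset R\mathbb B$, define
\[
F(x)=\{y:|x-y|>2d\},\qquad L(Q)=\Bigl\{x\in Q:\lambda\bigl(Q\cap F(x)\bigr)<\frac p2\lambda(Q)\Bigr\}.
\]
If $\lambda(L(Q))>\lambda_0$, then the average of $\lambda(L(Q)\cap F(x))$ over $x\in L(Q)$ is at least $p\,\lambda(L(Q))$. The same average is less than $\frac p2\lambda(Q)$. Therefore
\begin{equation}\label{eq:L}
\lambda(L(Q))\le\max\bigl(\lambda_0,\lambda(Q)/2\bigr).
\end{equation}

\emph{Step 3: containers.} Let $S\subset V$ have diameter at most $2d$. Start with $Q=R\mathbb B$, and repeat the following operation while $\lambda(Q)>\lambda_0$:
\begin{itemize}
\item if $S$ contains a point $X_j\notin L(Q)$, replace $Q$ by $Q\setminus F(X_j)$ and record the index $j$;
\item otherwise replace $Q$ by $L(Q)$ and record the symbol $*$.
\end{itemize}
The inclusion $S\subset Q$ is preserved. By~\eqref{eq:L}, each operation either multiplies $\lambda(Q)$ by at most $1-p/2$ or makes it at most $\lambda_0$. Thus the procedure stops after at most
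\[
T=\lceil2p^{-1}\log(1/\lambda_0)\rceil+1\le(\rho/\delta)^ne^{o(n)}
\]
operations. The final set $Q$ is determined by the recorded word and by the points whose indices occur in it.

There are at most $(m+2)^T$ possible words. Fix one, and condition on the points whose indices occur in it. If the resulting set $Q$ has $\lambda(Q)\le\lambda_0$, then the probability that $Q$ contains at least $k$ of the other points is at most $(em\lambda_0/k)^k$. For
\[
k=\lceil e^2m\lambda_0+T\log(m+2)+n\rceil\le(\rho/\delta)^ne^{o(n)},
\]
this probability is at most $e^{-k}\le(m+2)^{-T}e^{-n}$. So with probability at least $1-e^{-n}$, every $S\subset V$ of diameter at most $2d$ has at most $k+T$ points.

For large $n$, this event and the event of Step~1 occur simultaneously for some $V$. Every admissible partition of this set has at least $m/(k+T)\ge(R/\rho)^ne^{-o(n)}$ parts.
\end{proof}

\section{Results}

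\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:width}, the upper bound is Proposition~\ref{st:partition} with $K=1$. For $d\le1/2$, the matching lower bound is~\eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:beta}]
Put $\eta=(\log n/n)^{1/4}$. Use Theorem~\ref{thm:main} for $d\ge\eta$ and (F4) for $d<\eta$. For large $n$ we obtain
\[
\chi(n,d)\le\bigl(e^{\varepsilon}\Phi(d)\bigr)^n\quad\text{for all }0<d\le1,\qquad\text{where }\varepsilon=C_3\eta .
\]
Given $k\ge2^n$, take $d=e^{2\varepsilon}k^{-1/n}\le e^{2\varepsilon}/2$. The function $d\,\Phi(d)$ is nondecreasing, so $d\,\Phi(d)\le\cosh2\varepsilon\le e^{\varepsilon}$ for large $n$. Hence $\chi(n,d)\le(e^{2\varepsilon}/d)^n=k$. Together with~\eqref{eq:lower}, this gives $k^{-1/n}\le\beta_{n,k}\le e^{2\varepsilon}k^{-1/n}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
By (F2), a set of mean width at most 1 splits into at most $\exp(C_0\sqrt n)$ subsets of diameter at most $K=n^{1/4}$. Applying Proposition~\ref{st:partition} to each of them gives $\chi_w(n,d)\le(\Phi(d)+o(1))^n$.

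For $d\le1/2$ the lower bound is given by the ball. For $d>1/2$, apply Proposition~\ref{st:random} with $td$ in place of $d$, and shrink the set by the factor $2t$. This gives $\liminf_n\chi_w(n,d)^{1/n}\ge\Phi(td)$ for every $t>1$. It remains to let $t\to1$.
\end{proof}

Table~\ref{tab:bases} compares the bounds. The base in Theorem~\ref{thm:main} is smaller than that in Theorem~\ref{thm:BR} exactly when $d<\cos(\pi/8)=0.9238\ldots$

\begin{table}[ht]
\centering
\caption{Bases of the exponential bounds for $\chi(n,d)$, rounded to three decimals. Exact values of the growth rate are in bold.}
\label{tab:bases}
\begin{tabular}{|c|c|c|c|}
\hline
$d$ & the ball (lower bound) & Theorem~\ref{thm:BR} & Theorem~\ref{thm:main}\\
\hline\hline
$1/4$ & 4 & 4.062 & \textbf{4}\\
$1/3$ & 3 & 3.082 & \textbf{3}\\
$1/2$ & 2 & 2.121 & \textbf{2}\\
$0.6$ & 1.667 & 1.810 & 1.694\\
$0.7$ & 1.429 & 1.594 & 1.510\\
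$0.8$ & 1.250 & 1.436 & 1.391\\
$0.9$ & 1.111 & 1.317 & 1.309\\
\hline
\end{tabular}
\end{table}

\section{Conclusion}

We have found the growth rate of $\chi(n,d)$ for $d\le1/2$, and that of $\chi_w(n,d)$ for all $d$. These results are asymptotic. They do not determine $b(4)$, and they do not improve the known bounds on $b(n)$, which correspond to $d$ close to 1.

Two questions remain open. The first is whether $\chi(n,d)=(1/d+o(1))^n$ for some $d>1/2$. By Theorem~\ref{thm:width}, a proof would have to use more about a set of unit diameter than its mean width. The second is whether, for fixed $d\le1/2$, the factor $\exp(O(\sqrt{n\log n}))$ in Theorem~\ref{thm:main} can be replaced by a polynomial in $n$.

\appendix

\section{Coverings by balls}\label{app:balls}

The following estimate shows that the parts in Theorem~\ref{thm:main} cannot be replaced by balls when $d\le1/2$. For $d=1$ it is due to A.~Arman, A.~Bondarenko and A.~Prymak~\cite{ABP}, and we adapt their random construction. It is not used elsewhere in the paper.

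\begin{statement}
Fix $0<d\le1$. There are sets in $\R^n$ of diameter at most 1 whose coverings by balls of diameter $d$ contain at least
\[
\Bigl(\frac1{d\sqrt{1-d^2/4}}-o(1)\Bigr)^n
\]
balls.
\end{statement}

\begin{proof}
We double all lengths. Put $R=(1-d^2/4)^{-1/2}$, so that $1<R^2<2$. Choose $m=\lfloor(R/d)^n/4\rfloor$ independent uniform points in $R\mathbb B$.

If $x,y\in R\mathbb B$ and $|x-y|>2$, then $\langle x,y\rangle<R^2-2<0$, and hence $\langle x/|x|,y\rangle<-(2-R^2)/R$. For fixed $x$, all such $y$ lie in a ball of radius
\[
\sqrt{R^2-(2-R^2)^2/R^2}=d .
\]
Thus a chosen point is at distance greater than 2 from another chosen point with probability at most $m(d/R)^n\le1/4$. Delete all points for which this happens. By Markov's inequality, with probability at least $1/2$ we keep at least $m/2$ points. They form a set of diameter at most 2.

The smallest ball containing a finite set is determined by at most $n+1$ of its points. There are at most $(m+1)^{n+1}$ ways to select these from the chosen points. Fix a selection and condition on the selected points. If their ball has radius at most $d$, then it contains $k$ or more of the other points with probability at most $1/k!$. Take $k=\lceil(n+1)\log(m+1)\rceil+n+8$, so that $1/k!\le e^{-k}$. Then, with probability at least $1-e^{-n}$, every ball of radius $d$ contains at most $k+n+1=O(n^2)$ chosen points.

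The two events occur together with positive probability. The resulting set needs at least $m/O(n^2)=(R/d-o(1))^n$ balls of radius $d$.
\end{proof}

\end{document}
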